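\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{classification}}
\newtheorem*{thmB}{Theorem \ref{superrigidity}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Aut{\mathrm{Aut}}
\def\Out{\mathrm{Out}}
\def\Inn{\mathrm{Inn}}
\def\End{\mathrm{End}}
\def\im{\operatorname{im}}
\def\sm{\smallsetminus}

\title{Superrigidity in weight one for $\Aut(F_n)$ and $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any subgroup of finite index in $\Aut(F_n)$, where $n \geqslant 12$. We study irreducible complex representations of $\Gamma$, of arbitrary dimension, in which products of two disjoint twists have Jordan blocks of size at most two. We prove that unless all twists act with finite order, the representation or its dual is $H^1(F_n;W)$, where $F_n$ acts on $W$ through a finite group. If the Zariski closure of the image is almost simple, the representation or its dual is virtually a summand of the homology of a finite cover of the rose. This characterises the representations of Grunewald and Lubotzky.
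\end{abstract}

\section{Introduction}

A basic problem about $\Aut(F_n)$ and $\Out(F_n)$ is to find all their linear representations. In low dimensions one meets little beyond $\GL_n(\Z)$. This was shown by Potapchik--Rapinchuk~\cite{PR} for $\Aut(F_n)$ and by Kielak~\cite{K1,K2} for $\Out(F_n)$. For instance, every complex representation of $\Out(F_3)$ of dimension at most six factors through $\GL_3(\Z)$~\cite{K2}, and an example of Turchin--Willwacher~\cite{TW} shows that six is optimal.

In high dimensions the picture is richer. For every characteristic subgroup $R$ of finite index in $F_n$, the group $\Aut(F_n)$ acts on $H_1(R;\C)$, and Grunewald--Lubotzky~\cite{GL} found many arithmetic quotients of its finite index subgroups in this way. An analogue of Margulis superrigidity would say that these representations account for all semisimple ones. Such a statement has to cover every finite index subgroup and every dimension. The methods of~\cite{K1,K2} depend on torsion and on a bound on the dimension, so they do not apply. Nor can one appeal to the congruence subgroup property, which is open for $n \geqslant 3$. The strongest general result is the recent theorem of Hanany~\cite{H2}, extending Formanek--Procesi~\cite{FP}, that inner automorphisms always have virtually unipotent image. It does not say how the rest of the group acts.

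We prove superrigidity under a condition on Jordan blocks. A \emph{twist} is an automorphism which, in some basis $a_1,\dots,a_n$, has the form
\[ a_1 \mapsto w a_1, \qquad w \in \langle a_2,\dots,a_n\rangle, \]
and a \emph{double twist} is one of the form
\[ a_1 \mapsto w a_1, \quad a_2 \mapsto w' a_2, \qquad w,w' \in \langle a_3,\dots,a_n\rangle. \]
In both cases the other basis elements are fixed. Let $\Gamma$ have finite index in $\Aut(F_n)$. A representation of $\Gamma$ has \emph{weight zero} if every twist in $\Gamma$ acts with finite order. It has \emph{weight one} if it does not have weight zero and every double twist in $\Gamma$ acts with Jordan blocks of size at most two. The terminology is borrowed from the monodromy theorem of Hodge theory.

\begin{thmA}
Let $n \geqslant 12$ and let $\Gamma \leqslant \Aut(F_n)$ have finite index. The irreducible finite-dimensional complex representations of $\Gamma$ of weight one are precisely
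\[ H^1(F_n;W) \quad \textrm{and} \quad H^1(F_n;W)^*, \]
where $W$ runs over the irreducible representations of $F_n \rtimes \Gamma$ in which $F_n$ has finite image and which have weight zero for $\Gamma$. No two members of this list are isomorphic.
\end{thmA}

When the target is a simple group, the coefficients $W$ come from a finite group, and we obtain the following.

\begin{thmB}
Let $n \geqslant 12$, let $\Gamma \leqslant \Aut(F_n)$ have finite index, and let $\Gamma \to \GL(V)$ be an irreducible complex representation whose image has connected and almost simple Zariski closure. The following are equivalent.
\begin{enumerate}
\item $V$ has weight one.
\item There is a characteristic subgroup $R$ of finite index in $F_n$ such that, over a finite index subgroup of $\Gamma$, either $V$ or $V^*$ is a direct summand of $H_1(R;\C)$.
\end{enumerate}
\end{thmB}

Both theorems apply to finite index subgroups of $\Out(F_n)$ by taking preimages. There is no bound on the dimension or on the index, and no assumption of integrality or discreteness. The finite cover is constructed from the representation.

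The condition on Jordan blocks follows from a growth condition. Write $|\gamma|$ for the greatest length of the words $\gamma(a_i)$. If $\gamma$ is a double twist then $|\gamma^s| = O(|s|)$. Hence every representation in which $\gamma$ acts with norm $o(|\gamma|^2)$ has weight zero or one. On $H_1(R;\C)$ the norm is $O(|\gamma|)$.

Our proof is modelled on Steinberg's treatment of $\SL_n(\Z)$~\cite{S}, where one takes logarithms of elementary matrices and writes each as a commutator by means of a third index. Nielsen moves cannot play the role of elementary matrices here, since by Malestein--Putman~\cite{MP} they can have finite order in a representation with infinite image. We use all twists, and replace the third index by a pair of indices (Lemma~\ref{unit}). In Section 3 this lets us build an $F_n \rtimes \Aut(F_n)$-module $W$ from $V$, reversing the Long--Moody construction~\cite{L}. Hanany's theorem, applied to $W$, then gives the finite quotient of $F_n$. In Section 4 we find all submodules of $H^1(F_n;W)$ and pass to finite index subgroups.

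We do not prove superrigidity in full. It remains open whether representations of weight zero have finite image, and we do not treat representations with larger Jordan blocks.

\section{Notation and preliminaries}

Throughout, $n \geqslant 12$, and all representations (also called modules) are complex and finite-dimensional.

\begin{notation}
Let $F$ be the free group on $a_1,\dots,a_n$, and let $N = \{1,\dots,n\}$. A \emph{pair} is a two-element subset of $N$. For $J \subseteq N$ we put $F_J = \langle a_j \mid j \in J\rangle$, and we regard $\Aut(F_J)$ as a subgroup of $\Aut(F)$ fixing the other generators. Automorphisms act on the left. For $w \in F_{N \sm \{i\}}$ we define
\[ \lambda_i(w) : a_i \mapsto w a_i, \qquad \rho_i(w) : a_i \mapsto a_i w, \qquad \epsilon_i : a_i \mapsto a_i^{-1}, \]
with the other generators fixed.
\end{notation}

The group $\Aut(F)$ is generated by $\lambda_1(a_2)$, $\epsilon_1$ and the permutations of the basis. We have $\epsilon_i \lambda_i(w) \epsilon_i = \rho_i(w^{-1})$ and
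\begin{equation}\label{natural}
\gamma \lambda_i(w) \gamma^{-1} = \lambda_i(\gamma(w)) \qquad \textrm{for } \gamma \in \Aut(F_{N \sm \{i\}}).
\end{equation}

\begin{rmk}\label{induction}
Powers of twists are twists, and likewise for double twists. Taking a non-zero power of an invertible complex matrix does not change the sizes of its Jordan blocks. So weight zero and weight one are each preserved by duality, and by restriction and induction between finite index subgroups. A subquotient of a module of weight one has weight zero or one.
\end{rmk}

Every relation in Gersten's presentation~\cite{G} involves at most four indices. The same is true of the relations needed to adjoin $\epsilon_1$ and to form the semidirect product with $F$. We use this in the following form.

\begin{thm}[Gersten~\cite{G}]\label{gersten}
The group $F \rtimes \Aut(F)$ is the colimit, under inclusions, of its subgroups $F_J \rtimes \Aut(F_J)$ with $|J| \leqslant 4$.
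\end{thm}

Let $\partial_j$ denote the Fox derivatives, so that $\partial_j a_i = \delta_{ij}$ and $\partial_j(uv) = \partial_j u + u \, \partial_j v$. For an $F$-module $W$ and $\xi \in W$, let $e_j(\xi) \in Z^1(F;W)$ be the cocycle
\[ e_j(\xi)(g) = \partial_j g \cdot \xi. \]
It takes the value $\xi$ on $a_j$ and vanishes on the other generators. Thus $Z^1(F;W) = \bigoplus_j e_j(W)$. If $W$ is an $F \rtimes \Gamma$-module, then $\Gamma$ acts on $Z^1(F;W)$ and $H^1(F;W)$ by
\[ (\gamma b)(g) = \gamma \, b(\gamma^{-1}(g)). \]

Let $R$ be a normal subgroup of finite index in $F_J$, with quotient $G$. Conjugation makes $M = H_1(R;\C)$ a $\C G$-module, and each $\partial_j$ induces a $\C G$-linear map $M \to \C G$. For $j \in J$, $u \in R$ and $w \in R \cap F_{J \sm \{j\}}$ we have
\begin{equation}\label{fox}
\lambda_j(w)(u) = u + \partial_j u \cdot w \qquad \textrm{in } M.
\end{equation}

\begin{lem}\label{unit}
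Let $P$ be a pair, and let $R$ be a normal subgroup of finite index in $F_P$. There are elements $u_p \in H_1(R;\C)$, for $p \in P$, such that
\[ \sum_{p \in P} \partial_p u_p = 1 \qquad \textrm{in } \C[F_P/R]. \]
\end{lem}
\begin{proof}
Let $P = \{1,2\}$ and $G = F_P/R$. The sums $\partial_1 u_1 + \partial_2 u_2$ form a left ideal of $\C G$. If this ideal is proper, then it annihilates a non-zero vector $\xi$ in some unitary $G$-module. The cocycles $e_1(\xi)$ and $e_2(\xi)$ then vanish on $R$, so they descend to the finite group $G$ and are coboundaries. Hence there are vectors $\alpha$ and $\beta$ with
\[ \xi = (a_1 - 1)\alpha = (a_2 - 1)\beta \qquad \textrm{and} \qquad a_2 \alpha = \alpha. \]
It follows that $\langle \xi, \alpha\rangle = \langle (a_2-1)\beta, \alpha\rangle = 0$, and so $\langle a_1\alpha, \alpha\rangle = \|\alpha\|^2$. This forces $a_1 \alpha = \alpha$ and $\xi = 0$, a contradiction.
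\end{proof}

We need two deeper results. The first is the theorem of Boggi--Putman--Salter on pants homology, applied to a punctured sphere; see also~\cite[Section 2]{H1}.

\begin{thm}[Boggi--Putman--Salter {\cite[Theorem D]{BPS}}]\label{pants}
Let $R$ have finite index in a free group $F_k$, with $k \geqslant 2$. Then $H_1(R;\Q)$ is spanned by the elements of $R$ which lie in rank two free factors of $F_k$.
\end{thm}

\begin{thm}[Hanany {\cite[Theorem 1.2]{H2}, \cite[Proposition 4.1]{H1}}]\label{hanany}
Let $k \geqslant 3$.
\begin{enumerate}
\item In every representation of $\Aut(F_k)$, the image of $\Inn(F_k)$ is virtually unipotent.
\item If $\Gamma$ has finite index in $\Aut(F_k)$, then every $\Gamma$-invariant homomorphism $\Gamma \cap \Inn(F_k) \to \Q$ is zero.
\end{enumerate}
\end{thm}

We record a variant for semidirect products, deduced as in~\cite[Section 5]{H1}.

\begin{lem}\label{holomorph}
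Let $k \geqslant 3$. In every representation of $F_k \rtimes \Aut(F_k)$, the image of $F_k$ is virtually unipotent. If the representation is irreducible, this image is finite.
\end{lem}
\begin{proof}
The group $\Aut(F_k)$ acts by conjugation on the linear span of the image of $F_k$. By Theorem~\ref{hanany}(1), the image of $F_k$ modulo its centre is virtually nilpotent. So the identity component of the Zariski closure of the image is solvable. Its preimage $R$ is a characteristic subgroup of finite index in $F_k$, and acts by triangular matrices.

The diagonal characters of $R$ are permuted by $\Aut(F_k)$. If one of them had infinite image, we would obtain a non-zero homomorphism $R \to \Z$ invariant under a finite index subgroup $\Gamma$. Its restriction to $R \cap \Gamma$ would extend uniquely to an invariant homomorphism $\Gamma \cap \Inn(F_k) \to \Q$, contrary to Theorem~\ref{hanany}(2). This proves the first statement. In an irreducible representation the normal subgroup $F_k$ acts semisimply, which gives the second.
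\end{proof}

\begin{lem}\label{twist group}
In every representation of $\Aut(F)$, the image of $\lambda_i(F_{N \sm \{i\}})$ is virtually unipotent. If $\lambda_i(F_P)$ has finite image for some pair $P \not\ni i$, then so does $\lambda_i(F_{N \sm \{i\}})$, and the representation has weight zero.
\end{lem}
\begin{proof}
The first statement follows from \eqref{natural} and Lemma~\ref{holomorph}. The words $w$ for which $\lambda_i(w)$ acts unipotently form a subgroup $R$ of finite index. Under the second hypothesis, \eqref{natural} shows that every element of $R$ lying in a rank two free factor of $F_{N \sm \{i\}}$ acts trivially. By Theorem~\ref{pants}, the Zariski closure of the image of $R$ is a unipotent group with trivial abelianisation, so it is trivial.
\end{proof}

\section{Representations of $\Aut(F_n)$ of weight one}

In this section $V$ is an irreducible $\Aut(F)$-module of weight one. We use the same symbol for an automorphism and for its action on $V$.

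\begin{dfn}
For $J \subseteq N$ with $|J| \leqslant n-2$, and $i \notin J$, put
\[ R_J = \{ w \in F_J \mid \lambda_i(w) \textrm{ is unipotent on } V \}, \qquad M_J = H_1(R_J;\C). \]
For $w \in R_J$ define operators on $V$ by
\[ X_i(w) = \lambda_i(w) - 1, \qquad Y_i(w) = \rho_i(w) - 1. \]
We call $J$ \emph{small} if $|J| \leqslant 8$.
\end{dfn}

By Lemma~\ref{twist group} and \eqref{natural}, $R_J$ is a characteristic subgroup of finite index in $F_J$. It does not depend on $i$, and $R_I = R_J \cap F_I$ for $I \subseteq J$. We suppress the induced maps $M_I \to M_J$ from the notation. Whenever a pair $Q$ has been chosen, $u_q \in M_Q$ (for $q \in Q$) will denote elements given by Lemma~\ref{unit}.

Since $\lambda_i(w)$ is a double twist, we have $X_i(w)^2 = 0$. Hence $X_i(w^s) = sX_i(w)$ and $Y_i(w) = -\epsilon_i X_i(w) \epsilon_i$.

\begin{lem}\label{products}
Let $w,w' \in R_J$ and $i,j \notin J$. If $i \neq j$, or if $J$ is small, then $X_i(w)X_j(w') = 0$.
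\end{lem}
\begin{proof}
If $i \neq j$ the two operators commute, and
\[ 0 = \big(\lambda_i(w)\lambda_j(w') - 1\big)^2 = 2X_i(w)X_j(w'). \]

Now let $i = j$, with $J$ small. Choose a pair $P$ disjoint from $J \cup \{i\}$, and put $K = J \cup P$, so that $|K| \leqslant n-2$. Let $\mathfrak n$ be the Lie algebra of the Zariski closure of $\lambda_i(R_K)$. Every element of $\mathfrak n$ has square zero, so any $x,y \in \mathfrak n$ anticommute and $xy = \frac12[x,y] \in \mathfrak n$. A third element of $\mathfrak n$ both commutes and anticommutes with $xy$. Thus $\mathfrak n^3 = 0$. It follows that $u \mapsto X_i(w)X_i(u)$ is additive on $R_K$, and so defines a linear map $f : M_K \to \End(V)$.

Take $p \in P$ and $u \in R_P$. By \eqref{natural} and \eqref{fox},
\[ f(u + \partial_p u \cdot w') = X_i(w)\big(1 + X_p(w')\big)X_i(u)\big(1 - X_p(w')\big). \]
We know that $X_i(w)X_p(w') = 0$, and that $X_i(w)$ anticommutes with $X_i(u)$. So the right-hand side is $f(u)$, and $f(\partial_p u \cdot w') = 0$. By linearity,
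\[ f(w') = \sum_{p \in P} f(\partial_p u_p \cdot w') = 0. \qedhere \]
\end{proof}

In particular, for small $J$ the maps $X_i$ and $Y_i$ are additive on $R_J$. We extend them linearly to $M_J$.

\begin{lem}\label{relations}
The following identities hold.
\begin{enumerate}
\item If $J$ is small, $i \notin J$, $p \in J$, $u \in M_J$ and $w \in M_{J \sm \{p\}}$, then
\begin{equation}\label{bracket}
X_p(w)X_i(u) - X_i(u)X_p(w) = X_i(\partial_p u \cdot w).
\end{equation}
\item If $|J| \leqslant 6$, $i \notin J$, $w \in M_J$, and $Q$ is a pair disjoint from $J \cup \{i\}$, then
\begin{equation}\label{expand}
X_i(w) = \sum_{q \in Q} \big( X_q(w)X_i(u_q) - X_i(u_q)X_q(w) \big).
\end{equation}
\item If $|J| \leqslant 4$, $1,2 \notin J$, $w \in M_J$ and $\gamma = \lambda_1(a_2)$, then
\begin{equation}\label{conjugate}
\begin{aligned}
\gamma X_1(w) \gamma^{-1} &= X_1(a_2^{-1} \cdot w), & \gamma Y_1(w) \gamma^{-1} &= Y_1(w), \\
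\gamma X_2(w) \gamma^{-1} &= X_2(w) - X_1(a_2^{-1} \cdot w), \ & \gamma Y_2(w) \gamma^{-1} &= Y_2(w) - X_1(w),
\end{aligned}
\end{equation}
and $\gamma$ commutes with $X_k(w)$ and $Y_k(w)$ for $k \notin J \cup \{1,2\}$.
\item If $|J| \leqslant 4$, $i,j \notin J$ and $w,w' \in M_J$, then $X_i(w)Y_j(w') = 0$.
\end{enumerate}
\end{lem}
\begin{proof}
By linearity we may assume that $u$, $w$ and $w'$ are group elements.

(1) By \eqref{natural} and \eqref{fox}, for every integer $s$ we have
\[ \big(1 + sX_p(w)\big)X_i(u)\big(1 - sX_p(w)\big) = X_i(u) + sX_i(\partial_p u \cdot w). \]
Compare the coefficients of $s$.

(2) Apply (1) to $J \cup Q$ with $p = q$ and $u = u_q$, and sum over $q$.

(3) In $\Aut(F)$ we have
\begin{align*}
\gamma \lambda_1(w) \gamma^{-1} &= \lambda_1(a_2^{-1} w a_2), & \gamma \rho_1(w) \gamma^{-1} &= \rho_1(w), \\
\gamma \lambda_2(w) \gamma^{-1} &= \lambda_2(w) \lambda_1(a_2^{-1} w^{-1} a_2), & \gamma \rho_2(w) \gamma^{-1} &= \rho_2(w) \lambda_1(w^{-1}).
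\end{align*}
Replace $w$ by $w^s$ and compare the coefficients of $s$. The last assertion is clear.

(4) If $i \neq j$, conjugate Lemma~\ref{products} by $\epsilon_j$. If $i = j$, we may assume that $i = 1$ and $2 \notin J$. Conjugating Lemma~\ref{products} by $\epsilon_1\epsilon_2$ gives $Y_2(w)Y_1(w') = 0$. Conjugating this by $\gamma$ gives $(Y_2(w) - X_1(w))Y_1(w') = 0$.
\end{proof}

We now show that one of the two products in \eqref{bracket} vanishes. Which one it is will distinguish cohomology from homology.

\begin{prop}\label{orientation}
After possibly replacing $V$ by $V^*$, the following holds. Let $|I| \leqslant 3$, let $I \cup J$ be small, and take $p \in I \sm J$ and $i \notin I \cup J$. Then
\[ X_i(u)X_p(w) = -X_i(\partial_p u \cdot w) \qquad \textrm{for all } u \in M_I, \ w \in M_J. \]
\end{prop}
\begin{proof}
With $i,p,u,w$ as in the statement, call $X_i(u)X_p(w)$ a \emph{forward product} and $X_p(w)X_i(u)$ a \emph{backward product}. By \eqref{bracket}, we must show that all backward products vanish.

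As $V$ does not have weight zero, Lemma~\ref{twist group} gives a pair $P$ and $w \in M_P$ with $X_i(w) \neq 0$. By \eqref{expand}, some forward or backward product with $|I| = |J| = 2$ is non-zero. Passing to $V^*$ replaces each $X_i(w)$ by minus its transpose, and so interchanges the two kinds of product. We may therefore assume that such a forward product is non-zero.

For disjoint pairs $Q,Q'$ not containing $i$, put
\[ V_i(Q,Q') = \sum_{q \in Q, \ r \in Q'} \im \big( X_i(u_q)X_q(u_r) \big). \]

\medskip
\noindent\textbf{Step 1:} The space $V_i(Q,Q')$ depends only on $i$.
\medskip

Consider a forward product such that $I \cup J$ is disjoint from $Q \cup Q'$. Expand $X_i(u)$ by \eqref{expand} using $Q$, and then expand $X_q(u)$ using $Q'$. Lemma~\ref{products} gives $X_i(u_q)X_p(w) = 0$ and $X_i(u_q)X_r(u) = 0$, and hence
\begin{align*}
X_i(u)X_p(w) &= -\sum_{q \in Q} X_i(u_q)X_q(u)X_p(w) \\
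&= \sum_{q \in Q, \ r \in Q'} X_i(u_q)X_q(u_r)X_r(u)X_p(w).
\end{align*}
So the image of this forward product lies in $V_i(Q,Q')$.

In particular, two choices of $(Q,Q')$ with disjoint underlying four-element sets give the same space, whichever elements $u_q$ and $u_r$ are used. Since $n - 1 \geqslant 9$, any two four-element subsets of $N \sm \{i\}$ are joined by a chain in which consecutive sets are disjoint. This proves the claim. We denote the common space by $V_i$. It contains the image of every forward product $X_i(u)X_p(w)$ with $|I \cup J| \leqslant 5$, and so some $V_i$ is non-zero.

\medskip
\noindent\textbf{Step 2:} We have $V = \sum_j (V_j + \epsilon_j V_j)$.
\medskip

By irreducibility it suffices to show that the sum is invariant. It is clearly invariant under permutations of the basis. Given $j$, choose $Q$ and $Q'$ disjoint from $\{1,2,j\}$. Then $V_j$ and $\epsilon_j V_j$ are spanned by the images of the operators $X_j(u_q)X_q(u_r)$ and $Y_j(u_q)X_q(u_r)$ respectively. Both $\epsilon_1$ and $\lambda_1(a_2)$ commute with $X_q(u_r)$. Thus $\epsilon_1$ preserves $V_j + \epsilon_j V_j$. By \eqref{conjugate}, conjugation by $\lambda_1(a_2)$ takes each of our operators to a linear combination of itself and the forward products
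\[ X_1(u_q)X_q(u_r) \qquad \textrm{and} \qquad X_1(a_2^{-1} \cdot u_q)X_q(u_r). \]
These have images in $V_1$, by Step 1.

\medskip
\noindent\textbf{Step 3:} Every backward product vanishes.
\medskip

Fix $j$. The set $I \cup J \cup \{i,j\}$ has at most ten elements, so there is a pair $Q$ disjoint from it. By \eqref{expand} and Lemma~\ref{products},
\[ X_p(w)X_i(u) = \sum_{q \in Q} X_p(w)X_q(u)X_i(u_q). \]
Compute $V_j$ using pairs which do not contain $i$. Lemma~\ref{products} and Lemma~\ref{relations}(4) then show that $X_i(u_q)$ annihilates $V_j + \epsilon_j V_j$. Step 2 completes the proof.
\end{proof}

We can now reconstruct the coefficients.

\begin{thm}\label{reconstruction}
Let $V$ be an irreducible $\Aut(F)$-module of weight one. Then $V$ or $V^*$ is a subquotient of $H^1(F;W)$, for some $F \rtimes \Aut(F)$-module $W$ which has weight zero and in which $F$ has finite image.
\end{thm}
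\begin{proof}
We may assume that $V$ satisfies the conclusion of Proposition~\ref{orientation}. For $2 \leqslant |J| \leqslant 6$ put $T_J = M_J \otimes V$. The group $F_J \rtimes \Aut(F_J)$ acts on $T_J$ by
\[ g(w \otimes v) = (g \cdot w) \otimes v, \qquad \gamma(w \otimes v) = \gamma(w) \otimes \gamma v. \]
For $k \notin J$ define
\[ \sigma_k : T_J \to V, \qquad \sigma_k(w \otimes v) = -X_k(w)v. \]
By \eqref{natural} this map is $\Aut(F_J)$-equivariant. Let $Q$ be a pair disjoint from $J$, let $k \notin J \cup Q$, and let $g$ be either $1$ or $a_j^{\pm 1}$ with $j \in J$. Proposition~\ref{orientation} and Lemma~\ref{unit} give
\begin{equation}\label{transport}
\sigma_k(gt) = -\sum_{q \in Q} X_k(g \cdot u_q) \, \sigma_q(t) \qquad \textrm{for all } t \in T_J.
\end{equation}
Put $L_J = \bigcap_{k \notin J} \ker \sigma_k$ and $W_J = T_J/L_J$. Taking $g = 1$ in \eqref{transport}, we see that
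\begin{equation}\label{two suffice}
L_J = \bigcap_{q \in Q} \ker \sigma_q \qquad \textrm{for every pair } Q \textrm{ disjoint from } J.
\end{equation}
By \eqref{transport} and \eqref{two suffice}, $L_J$ is $F_J$-invariant. Hence $W_J$ is an $F_J \rtimes \Aut(F_J)$-module.

\medskip
\noindent\textbf{Step 1:} For $I \subseteq J$, the natural map $W_I \to W_J$ is an isomorphism.
\medskip

The map is well defined and injective by \eqref{two suffice}. For surjectivity we may assume that $I$ is a pair. Take $t \in T_J$ and a pair $Q$ disjoint from $J$, and put
\[ t' = \sum_{q \in Q} u_q \otimes \sigma_q(t) \in T_Q, \qquad t'' = \sum_{p \in I} u_p \otimes \sigma_p(t') \in T_I. \]
For $k \notin J \cup Q$, two applications of \eqref{transport} give $\sigma_k(t'') = \sigma_k(t') = \sigma_k(t)$. By \eqref{two suffice}, $t$ and $t''$ have the same image in $W_J$.

\medskip
\noindent\textbf{Step 2:} The spaces $W_J$ form a single $F \rtimes \Aut(F)$-module $W$, of weight zero.
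\medskip

Put $W = W_{\{1,2\}}$. For $2 \leqslant |J| \leqslant 4$, identify $W_J$ with $W$ through $W_{J \cup \{1,2\}}$. These identifications respect inclusions, so the groups $F_J \rtimes \Aut(F_J)$ act compatibly on $W$. This extends to $|J| = 1$, since two pairs with a common element lie in a triple. By Theorem~\ref{gersten}, the actions combine to give an action of $F \rtimes \Aut(F)$. Similarly, each $\sigma_k$ gives a well-defined map $W \to V$, which can be computed on $T_J$ for any $J \not\ni k$ with $2 \leqslant |J| \leqslant 4$.

Write $[t]$ for the image of $t$ in $W$. If $Q$ is a pair and $\gamma \in \Aut(F_{N \sm Q})$, then
\begin{equation}\label{far}
\gamma [u \otimes v] = [u \otimes \gamma v] \qquad \textrm{for } u \in M_Q, \ v \in V.
\end{equation}
Indeed, it is enough to check this on generators involving at most two indices, and for these it holds by definition.

Let $P$ and $Q$ be disjoint pairs, and take $i \notin P \cup Q$, $w \in R_P$ and $u \in M_Q$. By Lemma~\ref{products}, $\sigma_k(u \otimes X_i(w)v) = 0$ for all $k \notin P \cup Q$. So $[u \otimes X_i(w)v] = 0$ by \eqref{two suffice}, and \eqref{far} shows that $\lambda_i(R_P)$ acts trivially on $W$. By Lemma~\ref{twist group}, $W$ has weight zero.

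\medskip
\noindent\textbf{Step 3:} The linear map $\sigma : Z^1(F;W) \to V$ given by $\sigma \circ e_k = \sigma_k$ is equivariant.
\medskip

Let $\gamma = \lambda_1(a_2)$, and put $\tau_k = -\epsilon_k \sigma_k \epsilon_k : W \to V$. By \eqref{far}, $\tau_k[u \otimes v] = -Y_k(u)v$ whenever $u \in M_Q$ and $k \notin Q$. Computing on $T_Q$ with $Q$ disjoint from $\{1,2,k\}$, we obtain from \eqref{conjugate} that $\gamma$ commutes with $\sigma_k$ and $\tau_k$ for $k \geqslant 3$, and that
\begin{equation}\label{sigma}
\begin{aligned}
\gamma \sigma_1 \gamma^{-1} &= \sigma_1 a_2^{-1}, & \gamma \tau_1 \gamma^{-1} &= \tau_1, \\
\gamma \sigma_2 \gamma^{-1} &= \sigma_2 - \sigma_1 a_2^{-1}, \qquad & \gamma \tau_2 \gamma^{-1} &= \tau_2 - \sigma_1.
\end{aligned}
\end{equation}
In the same way, $\epsilon_1$ commutes with $\sigma_k$ and $\tau_k$ for $k \neq 1$, and conjugation by a transposition of the basis permutes the indices.

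The maps $e_k : W \to Z^1(F;W)$ satisfy the same identities as the $\sigma_k$, together with $\epsilon_1 e_1 \epsilon_1 = -e_1 a_1$. So it remains to show that the maps
\[ d_k = \tau_k - \sigma_k a_k : W \to V \]
vanish. From \eqref{sigma} and $\gamma a_1 \gamma^{-1} = a_2 a_1$ we find that $\gamma$ commutes with every $d_k$. Moreover $\epsilon_1 d_1 \epsilon_1 = d_1 a_1^{-1}$, while $\epsilon_1$ commutes with the other $d_k$. Hence $D = \sum_k d_k(W)$ is a submodule of $V$.

By symmetry each $d_k$ commutes with all $\lambda_i(a_j)$, and so with all $\lambda_i(w)$. As $\lambda_i(R_P)$ acts trivially on $W$, it acts trivially on $D$. Thus $D$ has weight zero, so $D \neq V$, and therefore $D = 0$.

\medskip
\noindent\textbf{Step 4:} Conclusion.
\medskip

The map $\sigma$ is non-zero, since $X_k(w) \neq 0$ for some pair $P$ and $w \in M_P$. Hence it is surjective. The functor $Z^1(F;-)$ is exact, so $V$ is a subquotient of $Z^1(F;W')$ for some composition factor $W'$ of $W$. The module $W'$ has weight zero, and $F$ has finite image in it by Lemma~\ref{holomorph}. The coboundaries form a quotient of the $\Aut(F)$-module $W'$, and so have weight zero. Therefore $V$ is a subquotient of $H^1(F;W')$.
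\end{proof}

\section{Finite index subgroups and the homology of covers}

In this section $\Gamma$ is any subgroup of finite index in $\Aut(F)$. We call an $F \rtimes \Gamma$-module \emph{admissible} if $F$ has finite image in it and it has weight zero for $\Gamma$. Admissible modules are semisimple over $F$, so $H^1(F;-)$ is exact on them.

\begin{prop}\label{submodules}
Let $W$ be a non-zero admissible module. Then $H^1(F;W)$ has weight one, and each of its $\Gamma$-submodules equals $H^1(F;W')$ for some $F \rtimes \Gamma$-submodule $W'$ of $W$.
\end{prop}
\begin{proof}
Induce the $\Gamma$-module $W$ to $\Aut(F)$. By Remark~\ref{induction} and Lemma~\ref{twist group}, the image of $\lambda_1(F_{N \sm \{1\}})$ in the result is a virtually unipotent torsion group, so it is finite. Since $F_{N \sm \{1\}}$ is a retract of $F$, there is a characteristic subgroup $R$ of finite index in $F$ with the following properties:
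\begin{itemize}
\item $R$ acts trivially on $W$;
\item the normal closure $\Lambda$ of $\lambda_1(R \cap F_{N \sm \{1\}})$ in $\Aut(F)$ lies in $\Gamma$ and acts trivially on $W$.
\end{itemize}
Neither property depends on the basis of $F$. For a cocycle $b$, the restriction $b|_R$ is an $F$-equivariant homomorphism $R \to W$, and it vanishes if and only if the class $[b]$ is zero.

For $w \in R \cap F_{N \sm \{i\}}$ put $X_i(w) = \lambda_i(w) - 1$, acting on $Z^1(F;W)$. Evaluating on the generators gives
\begin{equation}\label{picard}
X_i(w)b = -e_i(b(w)).
\end{equation}
This is additive in $w$, and we extend it linearly. For a pair $Q$, let the elements $u_q$ now be those given by Lemma~\ref{unit} for $R \cap F_Q$. If $k \notin Q$ and $g \in F_{N \sm \{k\}}$, then
\begin{equation}\label{move}
\sum_{q \in Q} e_q(\xi)(u_q) = \xi \qquad \textrm{and} \qquad \sum_{q \in Q} X_k(g \cdot u_q) \, e_q(\xi) = -e_k(g\xi).
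\end{equation}

By \eqref{picard}, $X_i(w)X_j(w') = 0$ when $i,j \in \{1,2\}$ and $w,w' \in R \cap F_{N \sm \{1,2\}}$. This holds in every basis, so double twists have Jordan blocks of size at most two.

The first identity in \eqref{move} shows that if $\xi \neq 0$, then every pair contains an index $q$ such that $e_q(\xi)$ is non-zero on the intersection of $R$ with the corresponding rank two free factor. Applying this to a pair $P$, we get a cocycle $b$ and $w \in R \cap F_P$ with $b(w) \neq 0$. Applying it to a disjoint pair, we get $q$ with $[e_q(b(w))] \neq 0$. Thus $\lambda_q(w)$ is a non-trivial unipotent on $H^1(F;W)$, and the weight is one.

Now let $U$ be a $\Gamma$-submodule of $H^1(F;W)$. Let $W'$ be the largest $F$-submodule of $W$ with $H^1(F;W') \subseteq U$. It is $\Gamma$-invariant. Passing to $W/W'$, we may assume that $W' = 0$, and we must show that $U = 0$.

Suppose that $0 \neq [b] \in U$. By Theorem~\ref{pants}, $b(w) \neq 0$ for some $w \in R$ lying in a rank two free factor. After a change of basis, $w \in F_P$ for a pair $P$. By \eqref{picard}, $[e_i(b(w))] \in U$ for all $i \notin P$. Consider
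\[ W'' = \{ \xi \in W \mid [e_i(\xi)] \in U \textrm{ for all } i \in N \}. \]
The second identity in \eqref{move}, with $g = 1$, shows that $\xi \in W''$ as soon as $[e_i(\xi)] \in U$ for two values of $i$. Hence $b(w) \in W''$. The same identity with $g = a_j^{\pm 1}$ shows that if $\xi \in W''$, then $[e_k(a_j^{\pm 1}\xi)] \in U$ for all $k \neq j$, and so $a_j^{\pm 1}\xi \in W''$. Thus $W''$ is a non-zero $F$-submodule with $H^1(F;W'') \subseteq U$, a contradiction.
\end{proof}

\begin{thm}\label{classification}
Let $n \geqslant 12$ and let $\Gamma \leqslant \Aut(F_n)$ have finite index. The irreducible finite-dimensional complex representations of $\Gamma$ of weight one are precisely
\[ H^1(F_n;W) \quad \textrm{and} \quad H^1(F_n;W)^*, \]
where $W$ runs over the irreducible representations of $F_n \rtimes \Gamma$ in which $F_n$ has finite image and which have weight zero for $\Gamma$. No two members of this list are isomorphic.
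\end{thm}
\begin{proof}
The listed modules are irreducible and of weight one by Proposition~\ref{submodules}.

Conversely, let $V$ be an irreducible $\Gamma$-module of weight one. The induced $\Aut(F)$-module has weight one, and contains $V$ on restriction to $\Gamma$. So one of its composition factors has $V$ as a $\Gamma$-subquotient, and that factor has weight one. By Theorem~\ref{reconstruction}, $V$ or $V^*$ is a $\Gamma$-subquotient of $H^1(F;W_0)$ for an admissible module $W_0$. By Proposition~\ref{submodules}, a composition series of the $F \rtimes \Gamma$-module $W_0$ induces a composition series of $H^1(F;W_0)$. Hence $V$ is on the list.

If $H^1(F;W) \cong H^1(F;W')$, then the graph of the isomorphism is $H^1(F;W'')$ for a submodule $W''$ of $W \oplus W'$. This submodule projects isomorphically to both factors, so $W \cong W'$.

Finally, suppose that $H^1(F;W) \cong H^1(F;W')^*$. Choose $R$ as in the proof of Proposition~\ref{submodules}, for $W \oplus W'$. Let $P,Q$ be disjoint pairs, and take $i \notin P \cup Q$, $q \in Q$, $w \in R \cap F_P$ and $u \in R \cap F_Q$. By \eqref{picard}, $X_q(w)X_i(u) = 0$ on $H^1(F;W')$. Transposing, $X_i(u)X_q(w) = 0$ on $H^1(F;W)$. By \eqref{picard} and \eqref{move}, on this module we then have
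\[ X_i(w) = -\sum_{q \in Q} X_i(u_q)X_q(w) = 0. \]
But we saw in the proof of Proposition~\ref{submodules} that some such $X_i(w)$ is non-zero.
\end{proof}

\begin{rmk}
It follows that an irreducible representation of weight one has dimension divisible by $n$ or by $n-1$, according to whether $F$ acts trivially on $W$ or not. It also preserves no non-zero bilinear or sesquilinear form, since the complex conjugate of $H^1(F;W)$ is $H^1(F;\overline W)$. In contrast, the homological representations of mapping class groups of closed surfaces preserve the intersection form.
\end{rmk}

\begin{thm}\label{superrigidity}
Let $n \geqslant 12$, let $\Gamma \leqslant \Aut(F_n)$ have finite index, and let $\Gamma \to \GL(V)$ be an irreducible complex representation whose image has connected and almost simple Zariski closure. The following are equivalent.
\begin{enumerate}
\item $V$ has weight one.
\item There is a characteristic subgroup $R$ of finite index in $F_n$ such that, over a finite index subgroup of $\Gamma$, either $V$ or $V^*$ is a direct summand of $H_1(R;\C)$.
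\end{enumerate}
\end{thm}
\begin{proof}
By Shapiro's Lemma, $H_1(R;\C)^* \cong H^1(F;\C[F/R])$ as $\Aut(F)$-modules. The module $\C[F/R]$ is admissible, so (2) implies (1) by Proposition~\ref{submodules} and Remark~\ref{induction}.

Assume (1). After possibly dualising, Theorem~\ref{classification} gives $V = H^1(F;W)$ with $W$ admissible. Take $R$ and $\Lambda$ as in the proof of Proposition~\ref{submodules}. The image of $\Lambda$ is an infinite normal subgroup of the image of $\Gamma$, and so has the same Zariski closure. Hence $\Lambda$ acts irreducibly on $V$. As $\Lambda$ acts trivially on $W$, it preserves $H^1(F;W')$ for every $F$-submodule $W'$. Therefore $W$ is an irreducible representation of $F/R$.

Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $F/R$. By Schur's Lemma it acts on $W$ by scalars. Since $\Aut(F)$ has property (T), by Kaluba--Kielak--Nowak~\cite{KKN}, the abelianisation of $\Gamma_0$ is finite. So a finite index subgroup $\Gamma_1 \leqslant \Gamma_0$ acts trivially on $W$. Now $W$ is a direct summand of $\C[F/R]$ as an $F \rtimes \Gamma_1$-module, and hence $V^*$ is a direct summand of $H_1(R;\C)$ as a $\Gamma_1$-module.
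\end{proof}

\end{document}
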